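# Tight contact 3-manifolds with infinite Giroux torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed irreducible tight contact 3-manifolds with infinite Giroux torsion. This answers a question of Colin, Giroux and Honda in the negative. The torsion is produced by a single bypass circulating between two thickened tori. Tightness follows from an explicit computation in sutured Floer homology over the field with four elements, together with a covering argument.

## 1. Introduction

The *Giroux torsion* of a contact 3-manifold is the supremum of the integers $n$ for which it contains
$$\big(T^2\times[0,2\pi n],\ \ker(\cos\theta\,dx-\sin\theta\,dy)\big).$$
It was introduced by Giroux [Gi2]. Gay [Ga] proved that positive torsion obstructs strong fillability. Colin, Giroux and Honda [CGH] proved that a closed 3-manifold carries only finitely many isomorphism classes of tight contact structures of each finite torsion.

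Overtwisted structures have infinite torsion. The introduction of [CGH] asks whether every tight structure on a closed 3-manifold has finite torsion, and the affirmative answer is recorded as a conjecture in [We, Lecture 10]. It would characterize tightness by finiteness of torsion, and it would mean that the finiteness theorem just quoted accounts for all tight structures.

The previous results are all affirmative. Torsion was computed for torus bundles by Giroux [Gi2]. Colin [Co] proved finiteness theorems for universally tight structures. Ghiggini and Honda [GH, Corollary 5] proved finiteness along a homologically nontrivial torus when the twisted Ozsváth–Szabó invariant is not a torsion element. We show that the conjecture is false.

**Theorem A.** *There are infinitely many closed irreducible 3-manifolds that carry a tight contact structure with infinite Giroux torsion. In each example the torsion is infinite along a single isotopy class of incompressible tori.*

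We first construct an example $Y$ with convex boundary, consisting of two thickened tori joined by three tubes. One tube carries a bypass. We push this bypass onto one of the tori, remove a trivial bypass from that torus through another tube, and repeat. The tubes are arranged so that one torus keeps gaining twisting while the other never loses any.

The main point is that $Y$ is nevertheless tight. Its untwisted contact invariant vanishes [GHV], but we find a local system over $\mathbb F_4$ for which the invariant is nonzero. We then pass to closed manifolds with the following result.

**Theorem B.** *Let $Y$ be a compact connected contact 3-manifold with nonempty convex boundary, and let $\mathbb K$ be a field of characteristic two. Suppose that the sutured contact invariant of $Y$, twisted by some character $H_2(Y;\mathbb Z)\to\mathbb K^\times$, is nonzero. Then $Y$ embeds in a closed tight contact 3-manifold.*

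Moving bypasses across a cutting surface is the idea behind Honda's state transitions [Ho3]. Lemma 7.1 is a variant of the surface decomposition arguments of [Ju] and [HKM2]. Theorem B is in the spirit of the contact closures of Baldwin and Sivek [BS].

## 2. Background

Contact structures are positive and cooriented. Boundaries are convex, with dividing set $\Gamma=\partial R_+$. As usual, we identify contact manifolds that differ by invariant collars and Giroux flexibility [Gi1].

### Arc diagrams

An *arc diagram* consists of a compact oriented surface $S$ without closed components, disjoint proper arcs $a_i$, and disjoint proper arcs $b_i$ with $\partial b_i=\partial a_i$. It describes the partial open book whose monodromy sends $a_i$ to $b_i$ [HKM2].

The associated contact manifold is the standard handlebody $S\times[0,1]$ with contact 2-handles attached along the curves $(a_i\times 1)\cup(b_i\times 0)$. We use three features of this description.

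- Adding a band to $S$ attaches a contact 1-handle.
- The region $R_+$ is $S$ cut along the $a_i$, and $R_-$ is $S$ cut along the $b_i$.
- To trace $\Gamma$, follow $\partial S$ and, at an endpoint of some $a_i$, jump to its other endpoint.

We always draw $b_i$ leaving each endpoint to the right of $a_i$. Looking into $S$, "right" is the direction in which $\partial S$ is oriented.

### The Floer complex

The Heegaard diagram of [HKM2, §2] is admissible and can be read on $S$ as follows. Its *points* are the interior crossings of $a$-arcs with $b$-arcs, together with one *contact point* for each pair $(a_i,b_i)$, represented by both endpoints of the pair. A *generator* is a set of points that uses each arc once. The set $\mathbf x$ of all contact points is the contact generator.

A *region* is a component of the complement of the arcs that contains no interval of $\partial S$. The corners of a region $R$ have alternating signs, and corners at contact points are positive. Let $\delta R$ be the signed sum of the corners. A *domain* from $\mathbf y$ to $\mathbf y'$ is an integer combination $\phi$ of regions with $\delta\phi=\mathbf y'-\mathbf y$. The generators joined to $\mathbf x$ by a domain span a direct summand of the complex, which we call the *contact summand*.

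Choose finitely many marked points $p$ off the arcs, with weights $t_p\in\mathbb K^\times$. The twisted differential counts holomorphic representatives of nonnegative index-one domains $\phi$, with weight $\prod t_p^{n_p(\phi)}$. The weights determine a character of the group $H_2$ of periodic domains, and every character arises in this way. An empty embedded polygon with convex corners has index one and count one [Ra, §9].

Call a contact manifold *detected* if $[\mathbf x]\ne0$ for some choice of weights.

### Results we quote

**(F1)** Being detected does not depend on the diagram, and a detected manifold is tight. See [HKM2], with twisted coefficients as in [GH, §3] and [Ma, §2].

**(F2)** Two tight structures on a ball that agree along the boundary are isotopic relative to the boundary [El].

**(F3)** A trivial bypass attachment produces an invariant collar [Ho3, §2]. On a torus with two essential dividing curves, an attachment is trivial if two consecutive intersection points of the attaching arc lie on one curve, the third lies on the other curve, and no contractible dividing curve is created.

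**(F4)** Consider a tight $T^2\times I$ whose boundary tori have the same slope and two dividing curves each. Suppose that the slopes of a sequence of parallel convex tori in it turn through a total angle of at least $k\pi$, where $k\ge1$. Then it is a boundary perturbation of the standard $T^2\times[0,n\pi]$ for some $n\ge k$ [Ho1, Theorem 2.2 and §5], [Gi2].

**(F5)** A signed dividing set on a surface $F$ determines an $S^1$-invariant contact structure on $F\times S^1$. The torus over a circle crossing the dividing set twice can be taken convex, with two vertical dividing curves. If $F$ is a disc and the dividing set contains both an arc and a closed curve, the structure is overtwisted. If $F$ is a pair of pants, every tight structure on $F\times S^1$ with vertical dividing curves on the boundary is isotopic to an $S^1$-invariant one [Gi3], [Ho2].

## 3. Sites and bridges

A *site* is a disc $D$ in a convex boundary that meets $\Gamma$ in three parallel arcs. Choose a point on each arc:

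- $m$ on the middle arc;
- $r$ on the arc across the positive strip from $m$;
- $\ell$ on the arc across the negative strip from $m$.

Let $\alpha\subset R_+$ be the chord $mr$ and let $\beta\subset R_-$ be the chord $m\ell$. Number the six points of $\Gamma\cap\partial D$ counterclockwise by $\mathbb Z/6$, so that the oriented strands are
$$m:3\to0,\qquad r:1\to2,\qquad \ell:5\to4 .$$

We use three handle attachments, with primes referring to a second site $D'$. Whenever an $a$-arc and its partner $b$-arc enter a band from opposite feet, we let them end at a common point on the side of the band that is oriented from the foot of $a$ to the foot of $b$. Then $b$ is to the right of $a$ at that endpoint.

**Bypass.** Add a band joining $r$ to $\ell$, and the pair $(\alpha,\beta)$. This is the handle description of the bypass along $\alpha\cup\beta$ [Oz]. The new strands are $5\to2$, $3\to4$ and $1\to0$. So we obtain a new site, rotated counterclockwise by two steps.

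**Empty bridge.** Add bands $mm'$, $r\ell'$ and $\ell r'$, and the two pairs $(\alpha,\beta')$ and $(\alpha',\beta)$. These pairs end on opposite sides of the band $mm'$ and do not cross in it. The new strands are $3\to4'$, $1\to0'$, $5\to2'$, and the same with primed and unprimed labels exchanged. Thus $k$ is joined to $(1-k)'$.

**Loaded bridge.** Add bands $rr'$ and $\ell\ell'$, and one pair $(\alpha\cup\alpha',\beta\cup\beta')$, whose arcs run over these bands and end at $m$ and $m'$. The new strands are $3\to0'$, $1\to2'$, $5\to4'$, and the same with labels exchanged. Thus $k$ is joined to $(3-k)'$.

Both bridges are symmetric in $D$ and $D'$. Topologically, each is a single 1-handle, namely a thickening of $(\alpha\cup\beta)\times I$.

**Lemma 3.1.** *Attaching a loaded bridge is equivalent to attaching a bypass at either site and then an empty bridge. The equivalence is the identity away from the two sites.*

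*Proof.* Let $O$ and $O'$ be invariant collars of slightly enlarged copies of $D$ and $D'$. They are tight balls, and it suffices to compare the two constructions on $O\sqcup O'$.

Both constructions give a ball. Both join $k$ to $(3-k)'$ across the neck, since $1-(k-2)=3-k$. The two dividing sets therefore differ by a power of the Dehn twist around the neck, which extends over the 1-handle. By flexibility and (F2), it remains to show that both balls are tight.

The ball $O^+$ obtained from $O$ by the bypass is tight, because this local model occurs in a basic slice. So the three dividing arcs on $\partial O\setminus D$ close up both the old site and the rotated site to a single circle. This forces them to be $2\to3$, $0\to5$ and $4\to1$. Hence $O$ has a disc as its page, with boundary points in the cyclic order $r,m,\ell$. In this page $\alpha$ and $\beta$ have disjoint interiors, and $\beta$ is to the right of $\alpha$ at $m$. The same holds for $O'$.

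Suppose that two arcs $a,b$ have the same endpoints and disjoint interiors, and that $b$ is to the right of $a$ at both ends. Then $b=\tau_c(a)$, where $\tau_c$ is the right-handed Dehn twist about the curve $c=a\cup b$, pushed into the interior. This applies directly to the loaded bridge.

For the empty bridge between $O^+$ and $O'$, use disc pages again, and put $c=\alpha\cup\beta'$ and $c'=\alpha'\cup\beta$. The arc $\alpha'$ misses $c$, and $\beta'$ misses $c'$. Therefore $\tau_{c'}\tau_c$ sends $\alpha$ to $\beta'$ and $\alpha'$ to $\beta$.

In both cases the partial monodromy extends to a product of right-handed Dehn twists. Both balls thus embed in Stein fillable manifolds, and so they are tight. ∎

## 4. The manifold $Y$

### A torus with three sites

Let $\omega=e^{2\pi \sqrt{-1}/3}$ and $T=\mathbb C/(1-\omega)\mathbb Z[\omega]$. The image of $\mathbb Z[\omega]$ in $T$ consists of three points $s\in\mathbb Z/3$. From each point $s$, three oriented unit segments run to $s+1$, in the directions $1,\omega,\omega^2$. These nine segments cut $T$ into six triangles. Call a triangle positive if it lies to the left of its edges.

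Let $D_s$ be a small disc around $s$. A *state* is a vector $d=(d_0,d_1,d_2)\in(\mathbb Z/3)^3$. It determines a dividing set $\Gamma_d$: inside $D_s$, join the incoming segment of direction $\omega^j$ to the outgoing segment of direction $\omega^{-d_s-j}$.

Each $D_s$ is then a site. The strand through $m_s$ goes straight ($j=d_s$), the strand through $\ell_s$ turns left ($j=d_s+1$), and the strand through $r_s$ turns right ($j=d_s+2$). A bypass at $D_s$ changes $d$ to $d+e_s$, where $e_s$ is the standard basis vector.

Tracing $\Gamma_{(0,0,1)}$ gives two curves, which pass through the nine points in the cyclic orders
$$(r_1,m_2,\ell_0)\qquad\text{and}\qquad(m_1,r_2,r_0,\ell_1,\ell_2,m_0).\tag{1}$$
The first curve has displacement $2\omega+\omega^2=\omega-1$, so both are essential.

We say that the state
$$d(j,i)=(j,j,j)+e_i$$
has *type* $i$.

**Lemma 4.1.** *The dividing set of $d(j,i)$ consists of two curves of direction $\pm\omega^j(\omega-1)$. For $s\ne i$, the bypass at $D_s$ is trivial.*

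*Proof.* Multiplication by $\omega$ adds $(1,1,1)$ to a state, and translation by $1$ permutes its entries cyclically. This proves the first statement and reduces the second to $d=(0,0,1)$.

By (1), the points $m_0,r_0$ lie on one curve and $\ell_0$ lies on the other. Likewise $m_1,\ell_1$ lie on one curve and $r_1$ lies on the other. The two bypasses give the states $(1,0,1)$ and $(0,1,1)$. These are obtained from $(0,0,1)$ by the symmetries above and complex conjugation, which sends $d$ to $-d$. So they have no contractible curves, and (F3) applies. ∎

### A thickened torus

Let $S$ be the cylinder $(\mathbb R/16\mathbb Z)\times[0,12]$ with a small disc around $(0,4)$ and a thin neighbourhood of $\{8\}\times[0,4]$ removed. It is a pair of pants. Draw the polygonal arcs with the following vertices, where $\equiv$ indicates a change of lift:

$$
\begin{aligned}
a&:\ (-6,0),\ (-6,4),\ (-10,6)\equiv(6,6),\ (2,6),\ (-2,4),\ (6,0);\\
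\alpha_0&:\ m_0=(-5,12),\ (-1,10),\ (1,12)=r_0;\\
\alpha_1&:\ m_1=(5,12),\ (5,9),\ (11,7)\equiv(-5,7),\ (-5,0)=r_1;\\
\alpha_2&:\ m_2=(0,0),\ (-3,1),\ (-3,7),\ (3,9),\ (3,12)=r_2 .
\end{aligned}
$$

A bar denotes the reflection $(x,y)\mapsto(-x,y)$. Put
$$b=\bar a,\qquad \beta_0=\bar\alpha_1,\qquad\beta_1=\bar\alpha_0,\qquad\beta_2=\bar\alpha_2 .$$
The arc $\beta_s$ starts at $m_s$, to the right of $\alpha_s$. Call its other endpoint $\ell_s$.

Let $N$ be the contact manifold with arc diagram $(S;a,b)$. Each of $a$ and $b$ cuts $S$ into two annuli, and $ab^{-1}$ is a commutator of free generators of $\pi_1S$. So $N$ has two boundary tori and fundamental group $\mathbb Z^2$, and hence $N\cong T^2\times I$.

Consider the boundary torus that contains the top circle of $S$. The $\alpha_s$ are disjoint arcs in its positive annulus, and the $\beta_s$ are disjoint arcs in its negative annulus. Reading the bottom of $S$ from left to right, and the top from right to left, gives exactly the cyclic orders (1).

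These orders determine the ribbon graph $\Gamma\cup\bigcup_s(\alpha_s\cup\beta_s)$. Its complementary regions are discs, both on this torus and on $T$. We can therefore identify this boundary torus with $(T,\Gamma_{(0,0,1)})$, preserving orientations, signs and all six chords.

**Definition.** The contact manifold $Y$ consists of two copies $N,N'$ of this piece, joined by a loaded bridge between $D_0$ and $D_0'$, and by empty bridges between $D_s$ and $D'_s$ for $s=1,2$.

## 5. The manifold $Y$ is tight

**Proposition 5.1.** *The manifold $Y$ is detected over $\mathbb F_4$.*

### Step 1: one copy of $S$

Write $z$ for the contact point of $(a,b)$, and $z_s$ for the corner between $\alpha_s$ and $\beta_s$ at $m_s$. The sixteen interior crossings are
$$A=(0,11),\quad E=(0,8),\quad F=(8,8),\quad G=(0,3),\quad H=(0,5),\quad L=(8,5),$$
$$B=(-3,11),\quad P_1=(-5,\tfrac12),\quad P_2=(-3,\tfrac32),\quad Q_1=(-5,6),\quad Q_2=(-3,6),$$
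and the reflections of the last five. They lie on the arcs as follows.

| | $\beta_0$ | $\beta_1$ | $\beta_2$ | $b$ |
|---|---|---|---|---|
| $\alpha_0$ | $z_0$ | $A$ | $B$ | |
| $\alpha_1$ | $F$ | $z_1$ | | $P_1,Q_1$ |
| $\alpha_2$ | | $\bar B$ | $z_2,E$ | $P_2,Q_2$ |
| $a$ | $\bar P_1,\bar Q_1$ | | $\bar P_2,\bar Q_2$ | $z,G,H,L$ |

There are twelve regions. Eight of them have the following corners:

$$
\begin{aligned}
\delta C_1&=z+Q_1-P_1-L, & \delta U&=Q_2+\bar Q_2-H-E,\\
\delta C_2&=P_1+Q_2-P_2-Q_1, & \delta V&=L+F-Q_1-\bar Q_1,\\
\delta C_3&=P_2+H-G-Q_2, & \delta W&=B+\bar B-E-A,\\
\delta Z_2&=z_2+G-P_2-\bar P_2, & \delta Z_0&=z_0+E+Q_1-B-Q_2-F .
\end{aligned}
$$

The other four are $\bar C_1,\bar C_2,\bar C_3$ and $Z_1=\bar Z_0$. The kernel of $\delta$ is generated by
$$\Pi=C_1+C_2+C_3-\bar C_1-\bar C_2-\bar C_3 .$$
Indeed, the coefficients of $z_s,A,E,F$ successively eliminate $Z_s,W,U,V$. The coefficients of $P_i,\bar P_i,z$ then determine the rest.

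**Lemma 5.2.** *Let $y$ be a set of four points, one in each row and each column of the table. Suppose that $y$ differs from $y_\emptyset=\{z_0,z_1,z_2,z\}$ by an element of the image of $\delta$. Then $y$ is $y_\emptyset$ or one of*
$$y_{02}=\{B,z_1,P_2,\bar P_1\},\qquad y_{12}=\{z_0,P_1,\bar B,\bar P_2\},$$
$$y_{01}=\{A,F,z_2,G\},\qquad y_{012}=\{A,F,P_2,\bar P_2\}.$$

The subscript $J$ of $y_J$ is the set of $s$ with $z_s\notin y_J$.

*Proof.* Give the points the following labels in $\mathbb Z^2$.

| Label | Points |
|---|---|
| $(0,0)$ | $z,z_0,z_1,z_2,P_1,P_2,\bar P_1,B$ |
| $(1,0)$ | $Q_1,Q_2,\bar Q_1,E,F,L$ |
| $(0,1)$ | $G,\bar P_2$ |
| $(1,1)$ | $H,\bar Q_2$ |
| $(0,-1)$ | $\bar B$ |
| $(-1,-1)$ | $A$ |

Each of the twelve expressions $\delta R$ has total label zero, so $y$ has total label zero. Consider the point of $y$ on $\beta_1$. The other three points have nonnegative labels.

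- If it is $z_1$, the other labels all vanish. This gives $y_\emptyset$ or $y_{02}$.
- If it is $\bar B$, we are forced to take $P_1$, then $\bar P_2$, then $z_0$.
- If it is $A$, the point on $a$ has a label with second coordinate $1$, so it is not on $\beta_0$. This forces $F$. The remaining pair is $\{z_2,G\}$ or $\{P_2,\bar P_2\}$. ∎

The following domains are empty embedded polygons with convex corners. The first is a rectangle and the others are hexagons. Consecutive summands share an edge.

$$
\begin{aligned}
y_{012}\to y_{01}&:\ Z_2,\\
y_{012}\to y_{12}&:\ W+Z_0+C_2,\\
y_{012}\to y_{02}&:\ W+Z_1+\bar C_2,\\
y_{12}\to y_\emptyset&:\ Z_2+C_3+U+Z_1+V+C_1,\\
y_{02}\to y_\emptyset&:\ Z_2+\bar C_3+U+Z_0+V+\bar C_1 .
\end{aligned}\tag{2}
$$

Each is the only nonnegative domain between its ends, since adding a nonzero multiple of $\Pi$ creates a negative coefficient.

The multiplicities of the $Z_s$ show that a nonnegative domain from $y_J$ to $y_I$ requires $I\subset J$. If $I=J$, the domain is zero. Set $h(\emptyset)=0$, $h(01)=h(02)=h(12)=1$ and $h(012)=2$. Then every nonzero nonnegative domain strictly lowers $h$.

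### Step 2: the generators for $Y$

The diagram of $Y$ consists of $S$, a second copy $S'$, and eight bands. Let $x_0$ be the contact point of the loaded bridge. For $s=1,2$, let $x_s$ and $x_s'$ be the contact points of $(\alpha_s,\beta_s')$ and $(\alpha_s',\beta_s)$.

In each band $m_sm_s'$, near its foot on $S'$, push $\alpha_s'$ across $\beta_s'$. This creates a bigon with corners $u_s$ and $v_s$, where $v_s$ is the corner nearer to $S'$.

The regions of the resulting diagram are the two bigons and twelve regions from each of $S$ and $S'$. The bigons have $\delta=v_s-u_s$. The formulas of Step 1 hold after the substitutions
$$z_0\mapsto x_0,\qquad z_0'\mapsto x_0,\qquad z_s\mapsto x_s+x_s'-u_s,\qquad z_s'\mapsto v_s\qquad(s=1,2).$$
The domains (2) remain empty embedded polygons with convex corners. On the unprimed side, a corner $z_1$ or $z_2$ is replaced by three corners.

Let $\mathbf y$ be a generator of the contact summand. Restrict a domain from $\mathbf y$ to $\mathbf x$ to each copy of $S$. By Lemma 5.2, the points of $\mathbf y$ in the two copies, completed by the appropriate $z_s$ and $z_s'$, form sets $y_J$ and $y'_{J'}$.

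Since $\alpha_0$ and $\alpha_0'$ are parts of one arc, $0\notin J\cap J'$. At each $s\in\{1,2\}$ there are four possibilities, which we record by a letter.

| Letter | Condition | Points of $\mathbf y$ in the bridge |
|---|---|---|
| $o$ | $s\notin J,\ s\notin J'$ | $x_s,x_s'$ |
| $u$ | $s\in J,\ s\notin J'$ | $u_s$ |
| $v$ | $s\in J,\ s\notin J'$ | $v_s$ |
| $w$ | $s\in J,\ s\in J'$ | none |

Write the generator as $[J,J';\sigma_1\sigma_2]$, where $\sigma_s$ is the letter at $s$, and omit $J'$ when it is empty. Define its degree by
$$\deg=h(J)+h(J')-\#\{s:\sigma_s\in\{v,w\}\}.$$
There are twenty generators. One has degree $2$, nine have degree $1$, nine have degree $0$, and one has degree $-1$. The contact generator $\mathbf x=[\emptyset;oo]$ has degree $0$.

### Step 3: the differential

The polygons (2), their primed copies and the bigons connect all twenty generators, and each lowers the degree by one. The periodic domains $\Pi$ and $\Pi'$ have index zero, because they have zero Euler measure and zero multiplicity at $\mathbf x$. Hence the index of every domain equals the drop in degree.

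By the substitutions above, this drop is the sum of the drop in $h(J)$, the drop in $h(J')$, and the multiplicities of the two bigons. A nonnegative domain of index one is therefore of exactly one of three kinds.

1. It is a bigon, which changes one letter $u$ to $v$.
2. It lies on the unprimed side and lowers $h(J)$ by one. At each $s\in\{1,2\}$ removed from $J$, it changes $u$ to $o$.
3. It lies on the primed side and lowers $h(J')$ by one. At each $s\in\{1,2\}$ removed from $J'$, it changes $w$ to $v$.

Put marked points of weights $t$ and $t'$ in $C_1$ and $C_1'$. The list (2) determines all coefficients of the differential, except those coming from $y_{01}\to y_\emptyset$ on either side. These remaining coefficients follow from $\partial^2=0$:

- The coefficient of $\mathbf x$ in $\partial^2[012;uu]$ shows that $[01;uo]\to\mathbf x$ has coefficient $1+t$.
- The equation $\partial^2[12,012;ww]=0$ shows that $[12,01;wv]\to[12;vv]$ has coefficient $1+t'$.
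- The equation $\partial^2[12,01;wu]=0$ then shows that $[12,01;wu]\to[12;vu]$ also has coefficient $1+t'$.

The full differential from degree one to degree zero is thus

$$
\begin{aligned}
\partial[01;uo]&=(1+t)\,\mathbf x+[01;vo],\\
\partial[02;ou]&=\mathbf x+[02;ov],\\
\partial[12;uu]&=t\,\mathbf x+[12;vu]+[12;uv],\\
\partial[012;uv]&=[012;vv]+[02;ov]+[12;uv],\\
\partial[012;vu]&=[012;vv]+[01;vo]+[12;vu],\\
\partial[12,01;wu]&=[12,01;wv]+(1+t')\,[12;vu],\\
\partial[12,02;uw]&=[12,02;vw]+[12;uv],\\
\partial[012,12;ww]&=[12,12;ww]+t'\,[012;vv],\\
\partial[12,012;ww]&=[12,12;ww]+[12,02;vw]+[12,01;wv].
\end{aligned}
$$

### Step 4: a cocycle

Define a linear functional $\lambda$ in degree zero by
$$\lambda(\mathbf x)=\lambda[02;ov]=\lambda[012;vv]=1,\qquad \lambda[12;uv]=\lambda[12,02;vw]=0,$$
$$\lambda[01;vo]=1+t,\quad\lambda[12;vu]=t,\quad\lambda[12,01;wv]=t(1+t'),\quad\lambda[12,12;ww]=t'.$$
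It vanishes on the first eight boundaries above. On the ninth it takes the value
$$t+t'+tt'.\tag{3}$$
Choose $t\in\mathbb F_4$ with $t^2+t+1=0$, and put $t'=t^2$. Then (3) vanishes. Since $\lambda(\mathbf x)=1$, the generator $\mathbf x$ is not a boundary. This proves Proposition 5.1. ∎

## 6. The torsion of $Y$ is infinite

**Proposition 6.1.** *The manifold $Y$ has infinite Giroux torsion along the central torus of $N$.*

*Proof.* A *piece in state $d$* is a contact manifold with one boundary component identified with $(T,\Gamma_d)$. By Lemma 4.1 and (F3), we have the following peeling rule.

> If $s\ne i$, a piece in state $d(j,i)+e_s$ is obtained from a piece in state $d(j,i)$ by attaching a bypass at $D_s$. The two pieces differ only by an invariant collar.

Suppose that $Y$ is presented as two pieces of the same type $i$, in states $d(j,i)$ and $d(j',i)$. Suppose that they are joined by a loaded bridge at a site $s\ne i$, and by empty bridges at the other two sites. The definition of $Y$ is such a presentation, with $i=2$ and $s=0$. Let $s'$ be the third element of $\mathbb Z/3$. We make two moves.

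*First move.* By Lemma 3.1, replace the loaded bridge by a bypass on the second piece and an empty bridge. The second piece now has state
$$d(j',i)+e_s=d(j',s)+e_i .$$
Peel off a bypass at $D_i$, and use Lemma 3.1 to load it into the bridge at $i$. The second piece now has type $s$.

*Second move.* Unload the bridge at $i$ onto the first piece. Its state becomes
$$d(j,i)+e_i=(j,j,j)-e_i=d(j-1,s)+e_{s'} .$$
Peel off a bypass at $D_{s'}$, and load it into the bridge at $s'$.

Both pieces now have type $s$, and the loaded bridge is at $s'\neq s$. This is a presentation of the kind we started with, so the two moves can be repeated indefinitely.

In each round, the first piece gains a bypass layer and loses only an invariant collar. The direction of its dividing curves changes from $\pm\omega^j(\omega-1)$ to $\pm\omega^{j-1}(\omega-1)$, so the slope turns by at least $\pi/3$.

After $3k$ rounds, the first piece is the union of $N$ and a layer $T^2\times I$. The layer has equal boundary slopes and total turning at least $k\pi$. It embeds in $Y$, so it is tight by Proposition 5.1. By (F4), it contains the standard $T^2\times[0,(k-1)\pi]$. Since $k$ is arbitrary, the torsion is infinite. ∎

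**Remark.** The choice of weights has the following explanation, which is not used in the proofs. By [GH], a full Lutz twist along a torus with weight $t$ multiplies the contact class by $1+t$. If a structure with nonzero class absorbs such a twist, one expects $1+t$ to equal a monomial in the weights. The vanishing of (3) says exactly that $1+t=t/t'$.

## 7. Closed manifolds

We fix the field $\mathbb K$. Disjoint unions of detected manifolds are detected, because the complex of a disjoint union is a tensor product. Contact 1-handles also preserve detection, because adding a band does not change the complex.

### A gluing lemma

Let $I_1,I_2,I_1',I_2'$ be disjoint intervals in the dividing set of a possibly disconnected contact manifold. Let $a_1,\dots,a_n$ be disjoint arcs in $R_+$ from $I_1$ to $I_2$, meeting each of these oriented intervals in the order $1,\dots,n$. Let $b_1,\dots,b_n$ be arcs in $R_-$ from $I_1'$ to $I_2'$ with the same properties.

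For $k=1,2$, attach a band from $I_k$ to $I_k'$. Draw it horizontally, with $I_k$ on the left, and mark points $1,\dots,n$ from left to right on its lower side. From the $i$-th point, draw $a_i$ diagonally up to the left and $b_i$ diagonally up to the right. After all the crossings, continue the arcs horizontally to the feet of the band.

Inside each band, $a_i$ crosses $b_j$ exactly when $j<i$. Add the $n$ pairs $(a_i,b_i)$ to the arc diagram. Topologically, this glues a neighbourhood of the graph $I_1\cup I_2\cup\bigcup a_i$ to a neighbourhood of the graph $I'_1\cup I'_2\cup\bigcup b_i$.

**Lemma 7.1.** *This operation preserves detection.*

*Proof.* Keep the old marked points and weights. Call the new contact points and the crossings in the two bands *band points*. At a band point, the upper and lower quadrants are positive, and the left and right quadrants are negative.

A region meets a band in squares and in half-strips running to a foot. Each of these has equally many positive and negative corners. So the coefficients of the band points in any $\delta\phi$ sum to zero. Every generator of the contact summand therefore contains exactly $n$ band points.

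These points match each $a_i$ with some $b_{\sigma(i)}$, where $\sigma$ is a permutation satisfying $\sigma(i)\le i$. Hence $\sigma$ is the identity, and the generator contains all the new contact points.

Consider a nonnegative domain between two such generators. At each new contact point, the two positive quadrants have multiplicities summing to zero, so the domain vanishes near that point. Its boundary has constant multiplicity along each new Heegaard curve, and this multiplicity is therefore zero.

Thus it is a domain of the old diagram. Its holomorphic representatives are the old ones, together with constant components at the new contact points. The new contact summand is consequently a summand of the old complex, with the same contact generator. ∎

### Reduction to one boundary torus

**Lemma 7.2.** *A connected detected manifold embeds in a detected manifold $X$ whose boundary is a torus with two essential dividing curves.*

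*Proof.* Attach contact 1-handles between different components of $\Gamma$ until $\Gamma$ is connected. Call the result $Y_0$. Its regions $R_\pm$ have one boundary component and the same genus $g$. Let $n=2g+1$.

Present $R_+$ as a ribbon graph with two vertices and $n$ edges, in the same cyclic order at both vertices. The cocores $a_i$ of the edges meet $\Gamma$ in the order $1,\dots,n,1,\dots,n$, and they cut $R_+$ into two discs. Let $I_1$ and $I_2$ be intervals containing the two groups of endpoints. Since $n$ is odd, the two components of $\Gamma\setminus(I_1\cup I_2)$ lie in different discs.

Choose arcs $b_i\subset R_-$ in the same way, with the four intervals in the cyclic order $I_1,I_2',I_2,I_1'$. Apply Lemma 7.1 to obtain $X$.

In the new positive region, the $k$-th band joins the disc just after $I_k$ to the disc containing $I_k'$. These are different discs, so the new positive region is an annulus. The same argument applies to the negative region. ∎

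The two graphs glued in this proof are spines of $R_\pm$. Topologically, then, $X$ is $Y_0$ with slightly shrunken copies of $R_+$ and $R_-$ identified.

### Inserting copies of $X$

Consider an $S^1$-invariant structure on $F\times S^1$, and a small disc $\Delta\subset F$ meeting the dividing set in one arc. To *insert $X$ at $\Delta$* is to replace $\Delta\times S^1$ by $X$, using any identification of the convex boundaries.

**Lemma 7.3.** *Let $F$ be a disc whose dividing set is a single arc. Inserting any number of copies of $X$ along this arc gives a detected manifold.*

*Proof.* By induction, it suffices to show that inserting two detected manifolds $X',X''$, each bounded by a torus with two essential dividing curves, gives a detected manifold.

Apply Lemma 7.1 to $X'\sqcup X''$ with $n=2$. Take $a_1,a_2$ to be spanning arcs of the annulus $R_+(\partial X')$, and $b_1,b_2$ to be spanning arcs of $R_-(\partial X'')$. The ordering condition means that the two graphs are spines of these annuli.

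The resulting detected manifold has the form $X'\cup\Lambda\cup X''$, where $\Lambda$ consists of two invariant collars and the new handles. In particular, $\Lambda$ does not depend on $X'$ or $X''$. Topologically, it is a pair of pants times $S^1$. The positive region of its outer boundary is $R_+(\partial X'')$ with two discs attached, each by one band. So all three boundary tori of $\Lambda$ have two vertical dividing curves.

To identify $\Lambda$, replace $X'$ and $X''$ by standard solid tori. These have an annulus as page and no arcs, so they are detected. By Lemma 7.1, every such filling of $\Lambda$ is tight. In particular $\Lambda$ is tight, and so it is $S^1$-invariant by (F5).

Now choose the filling that caps two boundary circles of the pair of pants with discs, each containing one dividing arc. The result is a tight invariant structure over a disc, whose dividing set has two endpoints. By (F5), this dividing set is a single arc, which must pass through both capping discs. Thus gluing $X'$ and $X''$ to $\Lambda$ is exactly their insertion along one arc. ∎

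### Proof of Theorem B

Take $X\supset Y$ from Lemma 7.2. Let $\Sigma_q$ be a closed surface of genus $q\ge1$, with dividing set two parallel nonseparating curves. Let $M_q$ be the closed contact manifold obtained from $\Sigma_q\times S^1$ by inserting $X$ at one disc $\Delta$. We show that $M_q$ is tight.

The universal cover of $\Sigma_q$ gives a covering $\widetilde M_q\to M_q$. The total space is $\mathbb R^2\times S^1$, with a copy of $X$ inserted at every lift of $\Delta$. The dividing set in $\mathbb R^2$ consists of properly embedded lines.

An overtwisted disc in $M_q$ would lift to $\widetilde M_q$. The lift would lie over a large disc $\Omega\subset\mathbb R^2$. We choose $\partial\Omega$ transverse to the dividing set and disjoint from the lifts of $\Delta$. The dividing set in $\Omega$ then consists of arcs.

If there is more than one arc, some two consecutive endpoints on $\partial\Omega$ belong to different arcs. Join these endpoints in an outer collar, and extend the others radially. This reduces the number of arcs and creates no closed curve. Repeating the step, we embed $\Omega$ in a disc with a single dividing arc.

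The overtwisted disc now lies in one of the manifolds of Lemma 7.3, which contradicts (F1). ∎

### Proof of Theorem A

Apply this construction to the manifold $Y$ of Section 4. By Proposition 5.1 and the proof of Theorem B, every $M_q$ is tight. By Proposition 6.1, it has infinite Giroux torsion along the central torus of $N$.

It remains to check the topological statements. The manifold $Y_0$ consists of two copies of $T^2\times I$ and some 1-handles. So it is irreducible, and the central torus of $N$ is incompressible in it. An irreducible sutured manifold carrying a tight contact structure is taut [HKM1], so $R_\pm(\partial Y_0)$ are incompressible.

It follows that $X$ is irreducible and that the torus remains incompressible in $X$. In particular $X$ is not a solid torus, so $\partial X$ is incompressible. Therefore
$$M_q=X\cup\big((\Sigma_q\setminus\Delta)\times S^1\big)$$
is irreducible, and the torus is incompressible in $M_q$.

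Finally, $\pi_1M_q$ surjects onto $\pi_1\Sigma_q$, so $b_1(M_q)\ge2q$. Hence the manifolds $M_q$ realize infinitely many diffeomorphism types. ∎
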